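\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=27mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\title{How many caps fit into a spherical set\\ avoiding prescribed angles?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\subset[-1,1]$ be closed, with largest element $t\in(-1,1)$. Write
$\alpha_X(n)$ for the maximum measure of a subset of the unit sphere in $\R^n$
having no inner product in $X$, and $V_n$ for the measure of a cap of diameter
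$\arccos t$. We prove that, outside explicit borderline cases, the ratio
$\alpha_X(n)/V_n$ either converges to an integer, which we compute, or grows
exponentially. For a single nonzero inner product $t<1/3$ the limit is
$\lceil(1+t)/(1-3t)\rceil$. We also settle the transition point: for $t=1/3$ the
ratio is asymptotic to $\sqrt{n/(2\log n)}$. The extremal examples are unions of
truncated caps. Three such caps disprove a conjecture of DeCorte and Pikhurko
about the sphere in $\R^3$.
\end{abstract}

\setlength{\parindent}{0mm}
\setlength{\parskip}{2mm}

\section{Introduction}

In 1974 Witsenhausen \cite{Wit} asked how much of the unit sphere
$S^{n-1}\subset\R^n$ can be covered by a measurable set without orthogonal pairs.
Exponentially small upper bounds were found by Frankl and Wilson \cite{FW} and
improved by Raigorodskii \cite{Rai}, and Kalai \cite{Kal} conjectured that two
opposite caps of radius $\pi/4$ are best. After a series of numerical bounds for
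$n=3$, beginning with \cite{DP} and ending with \cite{Cz}, the conjecture was
recently proved in all dimensions by Ibiapina, Gomes, Pio, Belo and Ferreira
\cite{Ib}.

DeCorte and Pikhurko \cite{DP} put the question in a general form. Given
$X\subset[-1,1]$, call $I\subset S^{n-1}$ \emph{$X$-avoiding} if
$\ip xy\notin X$ for all $x,y\in I$, and let $\alpha_X(n)$ be the supremum of the
normalised measures of such sets. They showed that for $n\ge3$ the supremum is
attained and depends only on the closure of $X$. They also conjectured that on
$S^2$, for a single inner product $t\le\cos\frac{2\pi}5$, one or two caps are
optimal. The method of \cite{Ib} deforms a pair of sets by mutually dual
projective maps, and these preserve no angle other than the right one. For other
angles there are exponential upper bounds of Frankl--R\"odl type \cite{FR,GL}.
Recently Davies \cite{Dav} proved the bound $(2+o(1))^{-n}$ for the density of
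sets avoiding one distance in $\R^n$. None of these works determines
$\alpha_{\{t\}}(n)$ up to a constant factor for any $t\ne0$ in $(-1,1)$.

We find $\alpha_X(n)$ up to a factor $1+o(1)$ for a large class of sets $X$.
Throughout the paper $X$ is closed, and
\[
 t=\max X\in(-1,1),\qquad \theta=\arccos t,\qquad
 c=\cos\tfrac\theta2,\qquad s=\sin\tfrac\theta2 .
\]
Thus $c^2-s^2=t$. An open cap of radius $\theta/2$ is $X$-avoiding; let $V=V_n$
be its measure. Call $X$ \emph{subcritical} if $\dist(q,X)<s^2$ for every
$q\in[0,t]$, which is vacuous when $t<0$. Call it \emph{supercritical} if
$\dist(q,X)>s^2$ for some $q\in[0,t]$. Put
\begin{equation}\label{eq:k}
 q_X=\sup\{q<t:\dist(q,X)>s^2\},\qquad
 k_X=\left\lceil c^2/|q_X|\right\rceil\quad\text{when }q_X<0 .
\end{equation}
Subcritical sets have $q_X<0$. Our first main result, Theorem~\ref{thm:main},
says that
\[
 \alpha_X(n)=(k_X+o(1))\,V_n\qquad\text{for subcritical }X,
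\]
provided that $-t$ is not the least element of $X\setminus\{-1\}$. For
supercritical $X$ the ratio $\alpha_X(n)/V_n$ is exponentially large
(Proposition~\ref{pr:lower}). In the case of one angle this reads
\begin{equation}\label{eq:single}
 \lim_{n\to\infty}\frac{\alpha_{\{t\}}(n)}{V_n}
 =\left\lceil\frac{1+t}{1-3t}\right\rceil,
 \qquad -1<t<\tfrac13,\quad t\ne0 .
\end{equation}
So the number of caps jumps infinitely often, at
$t=0,\frac17,\frac15,\frac3{13},\dots$, and the jumps accumulate at $1/3$. Our
second main result, Theorem~\ref{thm:crit}, describes this critical point:
\[
 \alpha_{\{1/3\}}(n)=(1+o(1))\sqrt{\frac n{2\log n}}\;V_n .
\]

The lower bounds use caps from which a small part has been cut off. This idea
goes back to Croft \cite{Cr}, and it appears in the work of de Oliveira Filho and
Vallentin \cite{OV} and of Davies \cite{Dav}. The difficulty lies in the upper
bounds, where the sets are arbitrary. The key step is Theorem~\ref{thm:two}.
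Roughly, it says that two sets of measures $\rho^n$ and $\sigma^n$, each with
small variance in every direction, realise \emph{every} inner product within
$\rho\sigma$ of their typical one. This lets us cut an avoiding set into pieces
that lie near caps. The Blaschke--Santal\'o inequality then bounds each piece
with the right constant.

The paper is organised as follows. Section~\ref{sec:prelim} lists the results
that we quote, and Section~\ref{sec:lower} gives the constructions. In
Section~\ref{sec:flat} we show that a missing angle is a zero of very high order
of the correlation function, and in Section~\ref{sec:two} we deduce the two-set
inequality. Section~\ref{sec:blocks} studies the pieces. The main theorems are
proved in Sections~\ref{sec:main} and~\ref{sec:crit}. Section~\ref{sec:three}
returns to $n=3$.

\section{Preliminaries}\label{sec:prelim}

We write $\lambda$ for the uniform probability measure on any sphere, $d$ for
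geodesic distance, and $B(e,r)$ for the open cap with centre $e$ and radius $r$.
The volume of $K\subset\R^m$ is $|K|$, and $\kappa_m$ is the volume of the unit
ball. Random variables are printed in bold. By inner regularity we may work with
Borel sets. A \emph{pair} $(P,Q)$ \emph{avoids} $\tau$ if $\ip xy\ne\tau$ for all
$x\in P$ and $y\in Q$.

Polar coordinates about $e\in S^{n-1}$ are written $x=\cos r\,e+\sin r\,\omega$,
where $\omega$ is a unit vector in $e^\perp$. Put
$\varrho(r)=\lambda(B(e,r))^{1/(n-1)}$. As $n\to\infty$ this tends to
$\sin\min(r,\pi/2)$, so $V_n^{1/n}\to s$. The function $\log\varrho$ is concave,
because $\sin^{n-2}$ is log-concave. Hence
\begin{equation}\label{eq:rho}
 \varrho(\theta/2+h)\le\varrho(\theta/2)\exp(\beta_nh),
 \qquad\text{where }\ \beta_n=(\log\varrho)'(\theta/2)\to\beta:=c/s,
\end{equation}
for $h$ of either sign.

We use the following standard results.

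\emph{Concentration} \cite{Le}. On $S^{m-1}$ we have
$\lambda\{x:\ip xe\ge a\}\le\exp(-ma^2/2)$ for $a\ge0$. Of two subsets at distance
at least $\phi$, the smaller has measure at most $2\exp(-(m-2)\phi^2/8)$.

\emph{The Blaschke--Santal\'o inequality} \cite{Sch}. Every convex body
$L\subset\R^m$ has an interior point $p$, its Santal\'o point, with
$|L|\,|(L-p)^\circ|\le\kappa_m^2$.

\emph{The Brenier--McCann theorem} \cite{Br,Mc}. Given probability densities $f$
and $g$ on $\R^n$, there is a convex $\Psi$ whose gradient maps $f$ to $g$. Its
Alexandrov Hessian satisfies $g(\nabla\Psi)\det D^2\Psi=f$ almost everywhere with
respect to $f$.

\emph{Slepian's inequality} \cite{LT}. For jointly Gaussian standard variables,
the probability that all of them are at most $z$ does not decrease when the
correlations are increased.

Finally, expanding $|\sum e_i|^2\ge0$ gives, for any unit vectors $e_1,\dots,e_N$,
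\begin{equation}\label{eq:plotkin}
 \sum_{i\ne j}\ip{e_i}{e_j}\ge-N .
\end{equation}

\section{Constructions}\label{sec:lower}

\begin{proposition}\label{pr:lower}
(a) If $q_X<0$, then $\alpha_X(n)\ge(k_X-o(1))V$.

(b) If $X$ is supercritical, then $\alpha_X(n)\ge\exp(\e n)V$ for some $\e>0$ and
all large $n$.

(c) If $X=\{1/3\}$, then $\alpha_X(n)\ge(1-o(1))\sqrt{n/(2\log n)}\,V$.
\end{proposition}

\begin{proof}
Fix $q<t$ and $\eta>0$ with $\dist(q,X)>s^2+5\eta$. Suppose that unit vectors
$e_1,\dots,e_N$ satisfy $|c^2\ip{e_i}{e_j}-q|\le\eta$ for $i\ne j$. In polar
coordinates about $e_i$, define $I_i$ by the conditions
$\theta/2-\eta<r<\theta/2$ and $|\ip\omega{e_j}|\le\eta$ for all $j\ne i$. Then
\[
 \lambda(I_i)\ge\left(1-o(1)-2N\exp(-(n-1)\eta^2/2)\right)V .
\]
Inner products inside $I_i$ exceed $t$. Those between $I_i$ and $I_j$ are within
$s^2+5\eta$ of $q$, so they lie below $t$ and outside $X$. Thus the $I_i$ are
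disjoint and their union is $X$-avoiding.

Part (a) is trivial if $k_X=1$. Otherwise we can choose $q$ in
$(-c^2/(k_X-1),0)$, and then there are $k_X$ unit vectors with all inner products
equal to $q/c^2$. For (b) choose $q\ge0$ and put
$e_i=\sqrt\gamma f_0+\sqrt{1-\gamma}f_i$. Here $\gamma=q/c^2$, and the $f_i$ are
exponentially many nearly orthogonal unit vectors perpendicular to the unit
vector $f_0$.

For (c), take the vertices $e_i$ of a regular simplex, with
$N=\lfloor(1-\eta)\sqrt{n/(2\log n)}\rfloor$ and
$\ip{e_i}{e_j}=\gamma=-1/(N-1)$. Let $I_i$ consist of those
$x\in B(e_i,\theta/2)$ with $\ip x{e_i-e_j}>s|e_i-e_j|$ for all $j\ne i$. Points
of different $I_i$ are at Euclidean distance more than $2s$, so their inner
product is below $t$. Let $\xi$ be the component of $\omega$ in the direction of
the projection of $e_j$ to $e_i^\perp$. As $c=\sqrt2s$, we have in the cap
\[
 \frac{\ip x{e_i-e_j}}{|e_i-e_j|}
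 =\cos r\sqrt{\tfrac{1-\gamma}2}-\xi\sin r\sqrt{\tfrac{1+\gamma}2}
 >s\left(\sqrt{1-\gamma}-\frac{\max(\xi,0)}{\sqrt2}\right).
\]
So the $j$-th condition holds whenever $\xi\le(1-o(1))/(\sqrt2N)$. Each cap
therefore loses a fraction at most $N\exp(-(1-o(1))n/(4N^2))=o(1)$.
\end{proof}

\section{Flatness of the correlation function}\label{sec:flat}

For $P,Q\subset S^{n-1}$, let $k(\phi)$ be the probability that $\bm x\in P$ and
$\bm y\in Q$, where $(\bm x,\bm y)$ is a uniform pair at distance $\phi$. This
function is shown to be continuous in \cite{DP}. In high dimensions it is far
smoother.

\begin{lemma}\label{lm:flat}
Let $n\ge6$ and $J=\lfloor(n-4)/2\rfloor$. Suppose that $(P,Q)$ avoids
$\cos\phi_0$, and that $\sin\ge b>0$ on the interval between $\phi_0$ and $\phi$.
Then
\[
 k(\phi)\le n\left(4|\phi-\phi_0|/b^2\right)^J .
\]
\end{lemma}

\begin{proof}
Expanding the two indicators in spherical harmonics gives
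$k(\phi)=\sum_\ell b_\ell C_\ell(\cos\phi)$, with $\sum|b_\ell|\le1$ by
Cauchy--Schwarz. The Gegenbauer polynomials $C_\ell$ are normalised by
$C_\ell(1)=1$. They are given by Laplace's integral
\[
 C_\ell(\cos\phi)=\E\,w(\phi)^\ell,\qquad w(\phi)=\cos\phi+i\bm\xi\sin\phi ,
\]
where $\bm\xi\in(-1,1)$ has density proportional to $(1-\xi^2)^{(n-4)/2}$; see
\cite{DX}. Put $a=(1-\bm\xi^2)\sin^2\phi/2$, so that $|w(\phi)|\le1-a$. All
derivatives of $w$ have modulus at most $1$ on the real line. Hence
$|w(\phi+z)|\le1-a+(\exp|z|-1)\le1$ for complex $z$ with $|z|\le a/2$. For
$j\le J$, Cauchy's estimate gives
\[
 \left|\frac{\mathrm d^j}{\mathrm d\phi^j}C_\ell(\cos\phi)\right|
 \le j!\left(\frac4{\sin^2\phi}\right)^j\E(1-\bm\xi^2)^{-j}
 \le n\,j!\left(\frac4{\sin^2\phi}\right)^j .
\]
The last step uses $\int_{-1}^1(1-\xi^2)^{(n-4)/2}\,\mathrm d\xi\ge4/(n-2)$. The
bound does not depend on $\ell$, so $k$ has $J$ continuous derivatives on
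$(0,\pi)$ and they obey the same bound.

If $P$ and $Q$ are compact, then $k$ vanishes on a neighbourhood of $\phi_0$, and
Taylor's theorem finishes the proof. The general case follows by inner
regularity.
\end{proof}

\section{A two-set inequality}\label{sec:two}

Fix a free ultrafilter on the set of dimensions $n$. From now on, limits, the
symbol $o(1)$ and the words ``for large $n$'' refer to this ultrafilter. It is
arbitrary, so the limits that we compute are true limits. For bounded sequences
of vectors $u=(u_n)$ and $v=(v_n)$, we write $\ip uv=\lim\ip{u_n}{v_n}$ in this
section, and we identify $u$ with $v$ if $|u-v|=0$.

A \emph{state} is a sequence $P=(P_n)$ of Borel sets $P_n\subset S^{n-1}$ whose
\emph{rate} $\rho(P)=\lim\lambda(P_n)^{1/n}$ is positive. A \emph{substate} is a
state made of subsets of the $P_n$. The state $P$ is \emph{pure} with \emph{mean}
$u$ if $|u_n|\le1$ and, for $\bm x$ uniform in $P_n$,
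\[
 \sup_{|w|\le1}\E|\ip{\bm x-u_n}w|\to0 .
\]
In that case, given finitely many bounded sequences $w$, we can discard a
fraction $o(1)$ of $P_n$ so that $\ip{x-u_n}{w_n}=o(1)$ uniformly on the rest. We
call this \emph{pinning} $P$ along these sequences. Pinning along $u$ puts $P$
inside a cap, which shows that
\begin{equation}\label{eq:var}
 \rho(P)^2\le1-|u|^2 .
\end{equation}

The next lemma is a simple form of a familiar principle, that a little entropy
buys small covariance; compare \cite{El}.

\begin{lemma}\label{lm:pure}
Every state has a pure substate of the same rate.
\end{lemma}

\begin{proof}
Let $b(E)$ denote the barycentre of $E$. Choose $E\subset P_n$ for which
\[
 |b(E)|^2+n^{-1/2}\log(\lambda(E)/\lambda(P_n))
\]
is within $n^{-1/2}$ of its supremum. Then
$\lambda(E)\ge\exp(-\sqrt n-1)\lambda(P_n)$. Given a unit vector $w$, halve $E$ at
the median $h$ of $\ip xw$. The halves have barycentres $b(E)\pm z$, where
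$|\ip zw|=\E|\ip{\bm x}w-h|$. One of these barycentres has squared length at
least $|b(E)|^2+|z|^2$, so $|z|^2\le2n^{-1/2}$. Finally,
$\E|\ip{\bm x-b(E)}w|\le2|z|$.
\end{proof}

We next show that, at a small cost in rate, the mean can be moved through a set
of large volume. The statement resembles the volume inequality for centroid
bodies \cite{LYZ}, and the determinant estimate is the one used in transport
proofs of the entropy power inequality \cite{Ri}.

\begin{lemma}\label{lm:transport}
Let $P$ be a state and $0<\mu<1$. There are compact subsets $K_n$ of the unit
ball, lying within distance $1/n$ of $\conv P_n$, such that
\[
 \lim(|K_n|/\kappa_n)^{1/n}\ge\rho(P)\sqrt{1-\mu^2}
\]
and the following holds. Whenever $a_n\in K_n$ and $|w_n|\le2$, the state $P$ has
a pure substate of rate at least $\mu\rho(P)$ whose mean $u'$ satisfies
$\ip{u'}w\ge\ip aw$.
\end{lemma}

\begin{proof}
Let $D=\{hx:x\in P_n,\ 1-1/n\le h\le1\}$, so that
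$|D|\ge\kappa_n\lambda(P_n)/2$. Let $\bm G$ be a standard Gaussian vector, with
density $f$. Take a convex $\Psi$ such that $\nabla\Psi(\bm G)$ is uniform in $D$.
Then $\det D^2\Psi=|D|f$ almost everywhere. Put
\[
 T(z)=\E\nabla\Psi(z+\mu\bm G),\qquad
 K_n=\{T(z):|z|^2\le(1-\mu^2)n\}.
\]
The map $T$ is the gradient of a smooth convex function. Its derivative dominates
$\E D^2\Psi(z+\mu\bm G)$, since the singular part of the Hessian of $\Psi$ is
positive semidefinite. By concavity of $\log\det$,
\[
 \log\det DT(z)\ge\log|D|-\tfrac n2\log2\pi-\tfrac12(|z|^2+\mu^2n).
\]
So $T$ is injective, and its Jacobian is at least
$|D|(2\pi)^{-n/2}\exp(-n/2)$ on our ball. The volume bound now follows from
Stirling's formula.

Let $a_n=T(z)$ and $\bm Z=z+\mu\bm G$. The logarithm of the density of $\bm Z$
relative to $f$, evaluated at $\bm Z$, equals
$-n\log\mu+(|\bm Z|^2-|\bm G|^2)/2$. It has mean at most $-n\log\mu$ and variance
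$O(n)$. Hence it exceeds $-n\log\mu+n^{3/4}$ with probability $O(n^{-1/2})$. The
variable $\ip{\nabla\Psi(\bm Z)}{w_n}$ lies in $[-2,2]$, so it is at least its
mean minus $n^{-1/4}$ with probability at least $n^{-1/4}/5$. Changing measure,
\[
 \prob\left[\ip{\nabla\Psi(\bm G)}{w_n}\ge\ip{a_n}{w_n}-n^{-1/4}\right]
 \ge\mu^n\exp(-o(n)).
\]
The radial projection of $\nabla\Psi(\bm G)$ is uniform in $P_n$. So the points
of $P_n$ with $\ip x{w_n}\ge\ip{a_n}{w_n}-2n^{-1/4}$ form a state of rate at least
$\mu\rho(P)$. Apply Lemma~\ref{lm:pure} to it.
\end{proof}

\begin{lemma}\label{lm:step}
Let $P$ and $Q$ be pure, with means $u$ and $v$, and let $0<\mu<1$. There are pure
substates $P'$ and $Q'$, of rates at least $\mu\rho(P)$ and $\mu\rho(Q)$, whose
means $u'$ and $v'$ have the following properties. Both $u'-u$ and $v'-v$ are
orthogonal to $u$ and $v$, and
\[
 \ip{u'-u}{v'-v}\ge(1-\mu^2)\rho(P)\rho(Q).
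\]
\end{lemma}

\begin{proof}
Pin $P$ along $u$ and $v$, and then take $K_n$ from Lemma~\ref{lm:transport}. Let
$p_n$ be the Santal\'o point of $\conv K_n$. Pin $Q$ along $u$, $v$ and $p$, and
let $L_n$ be the sets that Lemma~\ref{lm:transport} gives for $Q$. The pinning
ensures the orthogonality for all pure substates.

Choose $a_n\in K_n$ and $b_n\in L_n$ to maximise $h_n=\ip{a_n-p_n}{b_n-v_n}$. Then
$h_n>0$ and $L_n-v_n\subset h_n(\conv K_n-p_n)^\circ$. The Blaschke--Santal\'o
inequality gives $h_n^n\ge|K_n||L_n|/\kappa_n^2$, so
\[
 h:=\lim h_n\ge(1-\mu^2)\rho(P)\rho(Q).
\]
As $\ip{p-u}{b-v}=0$, we have $\ip{a-u}{b-v}=h$. Apply Lemma~\ref{lm:transport} to
$P$ with $w=b-v$, obtaining $\ip{u'-u}{b-v}\ge h$. Then apply it to $Q$ with
$w=u'-u$.
\end{proof}

\begin{theorem}\label{thm:two}
Let $P$ and $Q$ be pure states with means $u$ and $v$. Suppose that $(P_n,Q_n)$
avoids $\tau_n$, and that $\tau_n\to\tau\in[-1,1]$. Then
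\[
 |\ip uv-\tau|\ge\rho(P)\rho(Q).
\]
\end{theorem}

\begin{proof}
For $\tau=\pm1$ this follows from \eqref{eq:var} and Cauchy--Schwarz, so let
$|\tau|<1$. Put $q=\ip uv$ and $\pi_0=\rho(P)\rho(Q)$. We first claim that
\begin{equation}\label{eq:weak}
 \pi_0^2\le C|q-\tau|,
\end{equation}
where $C$ depends only on $\tau$. It suffices to prove this when $|q-\tau|$ is
small, say less than a small number $h$. By purity, the inner product of
independent uniform points of $P_n$ and $Q_n$ tends to $q$ in probability. So at
least half of the pairs have inner product within $h$ of $\tau_n$. Integrating
Lemma~\ref{lm:flat} over these angles gives
$\lambda(P_n)\lambda(Q_n)/2\le n(Ch)^J$. Take $n$-th roots and let $h$ decrease to
$|q-\tau|$.

Replacing $Q$ by $-Q$ and $\tau_n$ by $-\tau_n$ if necessary, assume that
$q\le\tau$. Suppose for a contradiction that $q+\pi_0=\tau+2\eta$ with $\eta>0$.
Choose $0<\delta<\eta^2/C$, and then $\mu<1$ with $2(1-\mu)/\delta<\eta$. As long
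as $q<\tau-\delta$, apply Lemma~\ref{lm:step} and update the pair as follows.

If $|u'-u|^2>\delta$, replace only $P$ by $P'$. Failing that, if
$|v'-v|^2>\delta$, replace only $Q$ by $Q'$. Such a step keeps $q$ fixed and lowers
$\pi_0$ by at most $1-\mu$. It raises $|u|^2+|v|^2$ by more than $\delta$. This sum
never decreases and is at most $2$, so there are at most $2/\delta$ such steps.

Otherwise replace both states. Then $q$ rises by $\ip{u'-u}{v'-v}$, which lies
between $(1-\mu^2)\pi_0$ and $\delta$. The new value of $\pi_0$ is at least $\mu^2$
times the old one. So $q+\pi_0$ does not decrease.

Throughout the process $q\le\tau$ and $q+\pi_0\ge\tau+\eta$, whence
$\pi_0\ge\eta$. Each step of the second kind thus raises $q$ by at least
$(1-\mu^2)\eta$, and the process stops. At the end $|q-\tau|\le\delta$ and
$\pi_0\ge\eta$, contrary to \eqref{eq:weak}.
\end{proof}

As a special case we recover a known density theorem of Frankl--R\"odl type.

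\begin{corollary}\label{cor:FR}
There is an $\e_0>0$ such that, for all sufficiently large $m$, no pair of subsets
of $S^{m-1}$ of measure at least $\exp(-\e_0m)$ avoids a number in
$[-0.99,0.99]$.
\end{corollary}

\begin{proof}
Otherwise, for a suitable ultrafilter, there is such a pair of states of rate $1$.
They have pure substates of rate $1$, whose means vanish by \eqref{eq:var}. This
contradicts Theorem~\ref{thm:two}.
\end{proof}

\section{Blocks}\label{sec:blocks}

We need two more tools. The first says that avoiding a small angle forces
separation, once a few points are removed.

\begin{lemma}\label{lm:sep}
There is an $\e>0$ such that, for all sufficiently large $m$, each Borel set
$P\subset S^{m-1}$ has a subset $P^*$ with
$\lambda(P\setminus P^*)\le\exp(-\e m)$ and the following property. If
$m^{-2}\le\phi\le1/10$ and $(P,Q)$ avoids $\cos\phi$, then $d(x,y)\ge0.8\phi$ for
all $x\in P^*$ and $y\in Q^*$. Moreover $(-P)^*=-P^*$.
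\end{lemma}

\begin{proof}
Say that $z$ is \emph{$\ell$-poor} for $P$ if $P$ has relative measure less than
$\exp(-2\e m)$ in $B(z,\ell)$. Let $P^*$ consist of those $x\in P$ such that, for
every power of two $\ell\in[m^{-2},1/5]$, less than a third of $B(x,\ell)$ is
$\ell$-poor. By Fubini's theorem, each of the $O(\log m)$ values of $\ell$ removes
measure at most $3\exp(-2\e m)$.

Suppose that $x\in P^*$ and $y\in Q^*$ have $d(x,y)<0.8\phi$. Pick a power of two
$\ell\in[\phi,2\phi)$. Some rotation $O$ takes $x$ to $y$ and moves no point by
more than $0.8\phi$. There is a $z\in B(x,\ell)$ such that $z$ is not $\ell$-poor
for $P$ and $z'=Oz$ is not $\ell$-poor for $Q$.

Let $E$ be a plane through the origin containing $z$ and $z'$. Slice both caps by
fixing the projection to $E$. In polar coordinates about $z$, all but an
exponentially small fraction of $B(z,\ell)$ has $r\ge0.99\ell$ and
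$|\omega_E|\le0.01$, at a rate independent of $\ell$. If $\e$ is small, then $P$
has density at least $\exp(-2\e m)/2$ on some slice
$\{a+h\zeta:\zeta\in S^{m-1}\cap E^\perp\}$ with these properties. The same is
true of $Q$ on a slice with parameters $a'$ and $h'$. Here
$h,h'\in[0.98\ell,\ell]$ and $|a-a'|\le0.8\phi+0.03\ell\le0.86\phi$. Points of
these slices are at distance $\phi$ exactly when
\[
 1-\ip\zeta{\zeta'}=\frac{4\sin^2(\phi/2)-|a-a'|^2-(h-h')^2}{2hh'} .
\]
The right-hand side lies in $[0.03,0.53]$. For small $\e$ this contradicts
Corollary~\ref{cor:FR}.
\end{proof}

The second tool is a standard consequence of the Blaschke--Santal\'o inequality.

\begin{lemma}\label{lm:santalo}
Let $K,L\subset\R^m$ be bounded Borel sets of positive volume, with
$\ip ab\le R$ for all $a\in K$ and $b\in L$, where $R>0$. Let $\bar a$ be the
barycentre of $K$, and $p$ the Santal\'o point of the closed convex hull of $L$.
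Then
\[
 |K|\,|L|\le\kappa_m^2\,(R-\ip{\bar a}p)^{m+1}/R .
\]
\end{lemma}

\begin{proof}
As $p$ is an interior point, $R-\ip ap>0$ on $K$. The map
$a\mapsto a/(R-\ip ap)$ is injective and sends $K$ into $(L-p)^\circ$. Its Jacobian
is $R(R-\ip ap)^{-m-1}$. By Jensen's inequality,
$|(L-p)^\circ|\ge|K|R(R-\ip{\bar a}p)^{-m-1}$.
\end{proof}

From here on we drop the index $n$, and inner products are again taken in $\R^n$.
Constants may depend on $t$. In polar coordinates about $e$, put
\[
 \Lambda(x)=\varrho(r)\omega .
\]
This is Lambert's projection. It carries $\lambda$ to normalised volume on the
unit ball of $e^\perp$. Let $\delta_0>0$ be a small constant, depending only on
$t$. A \emph{block} with \emph{centre} $e$ is a sequence of $\{t\}$-avoiding sets
$P$ such that
\[
 P\subset B(e,\theta/2+\delta_0),\qquad
 \lambda(P)\ge\exp(-o(n))V,\qquad \int_P\Lambda\,\mathrm d\lambda=0 .
\]

\begin{lemma}\label{lm:one}
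Every block satisfies $\lambda(P)\le(1+o(1))V$. There is a constant $C$ such that,
if $1\le M=o(n)$ and $\lambda(P)\ge\exp(-M)V$, then for large $n$
\[
 \lambda\{x\in P:|r-\theta/2|>CM/n\}\le\exp(-4M)V .
\]
\end{lemma}

\begin{proof}
Put $m=n-1$. Apply Lemma~\ref{lm:sep} to the section of $P$ at each value of $r$,
and let $P^*$ be the union of the resulting sets. It is Borel, by the way these
sets are defined. If $\delta_0$ is small, then \eqref{eq:rho} gives
$\lambda(P\setminus P^*)\le\exp(-\e n/2)V$. So the barycentre $\bar a$ of
$K=\Lambda(P^*)$ is exponentially small.

Let $x,y\in P^*$ have coordinates $(r,\omega)$ and $(r',\omega')$. Put
$h=r+r'-\theta$ and $\psi=d(\omega,-\omega')$. We claim that
\begin{equation}\label{eq:polar}
 \ip{\Lambda x}{-\Lambda y}=\varrho(r)\varrho(r')\cos\psi\le R\exp(-\beta|h|/10),
 \qquad R:=\varrho(\theta/2)^2\exp(3\beta/n^2).
\end{equation}
By \eqref{eq:rho} we have
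$\varrho(r)\varrho(r')\le\varrho(\theta/2)^2\exp(\beta_nh)$, which suffices when
$h\le n^{-2}$. Otherwise $r$ and $r'$ are within $\delta_0$ of $\theta/2$. Now
$\ip xy=\cos r\cos r'-\sin r\sin r'\cos\psi$. So the angle $\phi$ defined by
\[
 1-\cos\phi=\frac{\cos\theta-\cos(\theta+h)}{\sin r\sin r'}
 =(1+O(\delta_0))\,2\beta h
\]
does not occur between the section at $r$ and the negative of the section at $r'$.
Lemma~\ref{lm:sep} gives $\psi\ge0.8\phi$. Hence $\cos\psi\le\exp(-1.2\beta h)$
for small $\delta_0$, and the claim follows.

Note that $R^m=(1+o(1))V^2$ and $R\to s^2$. Lemma~\ref{lm:santalo} with $L=-K$
gives $\lambda(P^*)^2\le(1+o(1))V^2$, which proves the first assertion.

For the second, put $h_0=CM/n$ with $C$ large. Call a point \emph{deep} if
$r\le\theta/2-h_0/2$. By \eqref{eq:rho}, the deep points have measure at most
$\exp(-5M)V\le\lambda(P^*)/2$. So $K$ splits into halves $K_1$ and $K_2$ of equal
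volume, with no deep points in $K_1$. Let
$W=\{y\in P^*:r'\ge\theta/2+h_0\}$, which we may assume is not null, and put
$L=-\Lambda(W)$. By \eqref{eq:polar}, inner products between $K_i$ and $L$ are at
most $R_i$, where $R_1=R\exp(-\beta h_0/20)$ and $R_2=R$. The barycentres
$\bar a_i$ of the halves average to $\bar a$. So for one $i$ we have
$R_i-\ip{\bar a_i}p\le(R_1+R_2)/2+|\bar a|$. Lemma~\ref{lm:santalo} for this half
gives
\[
 \tfrac12\lambda(P^*)\lambda(W)\le2V^2\exp(-\beta CM/50).
\]
Thus $\lambda(W)\le\exp(-5M)V$ if $C$ is large. The deep points, $W$ and
$P\setminus P^*$ together have measure at most $\exp(-4M)V$.
\end{proof}

Next we see how two blocks obstruct each other. Fix $M$ with
$\log n\le M=o(n)$, and let $P$ be a block with $\lambda(P)\ge\exp(-M)V$. For a
unit vector $e'\ne\pm e$, let $f$ be the normalised projection of $e'$ to
$e^\perp$, and put $\xi=\ip\omega f$. The \emph{reach} of $P$ towards $e'$ is the
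largest $a$ with
\[
 \lambda\{x\in P:\xi\ge a\}=\exp(-3M)V .
\]

\begin{lemma}\label{lm:reach}
The following hold for large $n$.

(a) The reach is at least $-1/n$.

(b) If $\lambda(P)\ge\eta V$ for a constant $\eta>0$, then the reach is at least
$\eta'/\sqrt n$, where $\eta'>0$ depends only on $\eta$ and $t$.

(c) Let $P$ and $P'$ be blocks of measure at least $\exp(-M)V$, with centres $e$
and $e'\ne\pm e$. Let $a$ and $a'$ be their reaches towards each other's centres,
and put $\gamma=\ip e{e'}$. If $(P,P')$ avoids $\tau$, where
$c^2\gamma+s^2-\tau\to0$, then
\[
 c^2\gamma+s^2+cs\sqrt{1-\gamma^2}\,(a+a')\le\tau+O(M/n).
\]
\end{lemma}

\begin{proof}
For a uniform point of $P$ we have $\E[\varrho(\bm r)\bm\xi]=0$ and
$\prob[\bm\xi\ge a]\le n^{-2}$. Also $\E\varrho(\bm r)\to s$ by
Lemma~\ref{lm:one}. These facts are incompatible with $a<-1/n$, which proves (a).

They also give $\E[\varrho(\bm r)|\bm\xi|]\le2b$, where $b=\max(a,0)+n^{-2}$. So
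half of $P$ satisfies $\varrho(r)|\xi|\le4b$. In case (b), Lemma~\ref{lm:one} with
a constant in place of $M$ shows that three quarters of $P$ satisfy
$r=\theta/2+O_\eta(1/n)$. On the whole sphere, $\xi$ is independent of $r$ and has
density $O(\sqrt n)$. So the points with both properties have measure
$O_\eta(b\sqrt n\,V)$. This is at least $\eta V/4$, which proves (b).

For (c), start with the points of $P$ having $\xi\ge a$. By Lemma~\ref{lm:one},
\eqref{eq:rho} and concentration, at least half of them satisfy
$|r-\theta/2|=O(M/n)$ and $\xi^2=O(M/n)$. They lie in a cap of measure
$\exp(O(M))V$. So $P$ has density $\exp(-O(M))$ on a slice on which $r$ and $\xi$
are fixed and satisfy all three conditions. Choose a slice for $P'$ in the same
way. Both slices are parametrised by the unit sphere orthogonal to $e$ and $e'$.
If the parameters $\zeta$ and $\zeta'$ make an angle $\psi$, the inner product of
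the corresponding points is
\[
 \tau+\Delta-(s^2+o(1))(1-\cos\psi).
\]
Here $\Delta$ and the $o(1)$ term are constant on the slices, and
\[
 \Delta=c^2\gamma+s^2+cs\sqrt{1-\gamma^2}\,(\xi+\xi')-\tau+O(M/n)=o(1).
\]
We must show that $\Delta\le O(M/n)$, so assume that $\Delta\ge M/n$. Then the two
sets of parameters avoid an angle $\phi$ with $\sqrt\Delta\le\phi=o(1)$. By
Lemma~\ref{lm:sep} they have subsets of measure $\exp(-O(M))$ at distance at least
$0.8\phi$. Concentration gives $n\phi^2=O(M)$, as required.
\end{proof}

It remains to find the blocks. In the next lemma, an assertion about parts is
meant for every choice of parts in each dimension. Since the worst choice is
allowed, the resulting estimates are uniform over all parts.

\begin{lemma}\label{lm:decomp}
Let $X$ be subcritical or equal to $\{1/3\}$, and let $I$ be a sequence of
$X$-avoiding sets. Apart from a set of measure less than $V/n$, the set $I$ splits
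into finitely many parts, each of which is a block. If $e$ and $e'$ are the centres
of two different parts, then $q=\lim c^2\ip e{e'}$ satisfies $q\le0$ and
$\dist(q,X)\ge s^2$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ much smaller than $\delta_0$. We first show that if a substate $P$
of $I$ has rate at least $s$, then so does its largest intersection with a cap of
radius $\theta/2+\delta$.

Suppose that $X$ is subcritical. Pass to a pure substate of the same rate, with
mean $u$. Theorem~\ref{thm:two} gives $\dist(|u|^2,X)\ge s^2$. So
$|u|^2\notin[0,t]$, and hence $|u|^2\ge t+s^2=c^2$. Now pin along $u$.

Suppose that $X=\{1/3\}$, and let $0<\mu<1$. By averaging, $P$ meets a cap of radius
$\arcsin\mu$ in a state of rate at least $\mu s$. A pure substate of the same rate
has $|u|^2\ge1-\mu^2$. Theorem~\ref{thm:two} gives
$\bigl||u|^2-1/3\bigr|\ge\mu^2/3$. As $1-\mu^2>(1-\mu^2)/3$, it follows that
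$|u|^2\ge(1+\mu^2)/3$. Pin along $u$ and let $\mu\to1$.

Now decompose $I$ greedily. While the remainder has measure at least $V/n$, choose
$z$ so that $B(z,\theta/2+\delta)$ contains as much of it as possible. Then remove,
as a new part, its intersection with $B(z,\theta/2+2\delta)$. In each dimension
this stops after finitely many steps.

Let $P$ be a part. By the above, $P\cap B(z,\theta/2+\delta)$ has rate at least
$s$. Any pure substate of $P$ of rate at least $s$ has mean $u$ with
$\lim\ip uz\ge\cos(\theta/2+2\delta)$. So $|u|^2>t$, and Theorem~\ref{thm:two}
with \eqref{eq:var} forces $|u|=c$. Thus the direction of $u$ is close to $z$ when
$\delta$ is small. Two such means $u$ and $u'$ therefore have $\lim\ip u{u'}>t$. By
Theorem~\ref{thm:two} this limit is at least $t+s^2=c^2$, so $u=u'$. It follows
that $P$ itself is pure with mean $u$. Otherwise a constant fraction of $P$ would
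be separated from $u$ by a slab of constant width, and Lemma~\ref{lm:pure} would
produce a different mean.

Let $e$ minimise $\int_P\Phi(d(x,e))\,\mathrm d\lambda(x)$, where
$\Phi(r)=\int_0^r\varrho$. Differentiating gives
$\int_P\Lambda\,\mathrm d\lambda=0$. By purity, the integral divided by
$\lambda(P)$ converges to a strictly decreasing function of $\lim\ip ue$. So
$|u-ce|\to0$. Thus $e$ is close to $z$, and $P$ is a block with centre $e$.

Finally, $\lim\ip uz\ge\cos(\theta/2+\delta)$, while a later part has mean $u'$
with $\lim\ip{u'}z\le\cos(\theta/2+2\delta)$. So $u\ne u'$, and
$q=\lim\ip u{u'}<c^2$. Theorem~\ref{thm:two} gives $\dist(q,X)\ge s^2$, and hence
$q\le t-s^2$. Under either hypothesis on $X$ this implies $q\le0$.
\end{proof}

\section{The number of caps}\label{sec:main}

We can now prove the first main result.

\begin{theorem}\label{thm:main}
Let $X$ be subcritical, and suppose that $-t$ is not the least element of
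$X\setminus\{-1\}$. Then $\alpha_X(n)/V_n\to k_X$ as $n\to\infty$.
\end{theorem}

\begin{proof}
The lower bound is Proposition~\ref{pr:lower}(a). For the upper bound, apply
Lemma~\ref{lm:decomp} to any sequence of $X$-avoiding sets. The closed set
$\{q\le0:\dist(q,X)\ge s^2\}$ does not contain $0$: for $t\ge0$ this is
subcriticality, and for $t<0$ we have the bound $q\le t-s^2$ from the last proof,
so we may intersect with $(-\infty,t]$ first. Thus the inner products of the
centres are negative and bounded away from $0$. By \eqref{eq:plotkin} the number
of parts is bounded. Discard the parts of measure $o(V)$, and let $P_1,\dots,P_N$
be the others, with centres $e_1,\dots,e_N$. By Lemma~\ref{lm:one} it suffices to
prove that $N\le k_X$. We may assume that $N\ge2$.

Suppose first that $\ip{e_i}{e_j}\to-1$ for some pair. A third centre cannot have
a negative limiting inner product with both, so $N=2$. Since
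$\dist(-c^2,X)\ge s^2$, the set $X$ misses $(-1,-t)$. By hypothesis $-t\notin X$.
So every $q$ slightly above $-c^2$ has $\dist(q,X)>s^2$, and $k_X\ge2$.

Now suppose that there is no such pair, and put $q_{ij}=c^2\ip{e_i}{e_j}$. We claim
that $\dist(q_{ij},X)>s^2$ for large $n$. Otherwise there are $\tau=\tau_n\in X$
with $|\tau-q_{ij}|\le s^2$. By Lemma~\ref{lm:decomp}, $|\tau-q_{ij}|\to s^2$.
Replacing $P_j$ and $\tau$ by $-P_j$ and $-\tau$ if necessary, we get
$0\le q_{ij}+s^2-\tau=o(1)$. Parts (b) and (c) of Lemma~\ref{lm:reach}, with
$M=\log n$, now give $1/\sqrt n=O(\log n/n)$, which is absurd.

The set in \eqref{eq:k} is open, so the claim gives $q_{ij}<q_X$. By
\eqref{eq:plotkin} we have $N-1<c^2/|q_X|$, that is, $N\le k_X$.
\end{proof}

For $X=\{t\}$, subcriticality means $t<1/3$, and $q_X=t-s^2=(3t-1)/2$. This gives
\eqref{eq:single}. For the subcritical sets that the theorem excludes, the proof
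shows that all limit points of the ratio lie between $k_X$ and $\max(k_X,2)$. The
exclusion is needed, since $X=\{0\}$ has $k_X=1$ while two caps fit.

\section{The critical inner product}\label{sec:crit}

In this section $X=\{1/3\}$, so $c^2=2/3$ and $s^2=1/3$. The number of blocks is no
longer bounded. We show that a block with $N$ neighbours must reach about
$\sqrt{2\log N/n}$ towards most of them.

\begin{lemma}\label{lm:count}
Let $2\log n\le M=o(n)$ and $\exp(M/5)\le N\le\exp(M/2)$. If $N$ of the parts in
Lemma~\ref{lm:decomp} have measure at least $\exp(-M)V$, then
\[
 4N^2\log N\le(1+o(1))n .
\]
\end{lemma}

\begin{proof}
Let the parts be $P_i$, with centres $e_i$, and put
$\gamma_{ij}=\ip{e_i}{e_j}$. By Lemma~\ref{lm:decomp}, $\gamma_{ij}\le o(1)$
uniformly. Let $\epsilon=C_1M/n$ for a large constant $C_1$. Call a pair $i\ne j$
\emph{close} if $\gamma_{ij}\ge-(\epsilon+1/N)^{1/2}$. For close pairs
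$\gamma_{ij}=o(1)$, so Lemma~\ref{lm:reach} applies. Let $a_{ij}$ be the reach of
$P_i$ towards $e_j$. Parts (a) and (c) of that lemma show that
$\gamma_{ij}\le\epsilon$ for all pairs, and that
\begin{equation}\label{eq:pair}
 a_{ij}+a_{ji}\le(\sqrt2+o(1))(\epsilon-\gamma_{ij})\qquad\text{for close pairs.}
\end{equation}
By \eqref{eq:plotkin}, the nonnegative numbers $\epsilon-\gamma_{ij}$ sum to at
most $N+\epsilon N^2$ over ordered pairs. In particular all but $o(N^2)$ pairs are
close.

Fix a small $\eta>0$ and put $z=(1-\eta)\sqrt{2\log N}$. We claim that for each $i$,
fewer than $\eta N$ indices $j$ are close to $i$ and have $a_{ij}\le z/\sqrt n$.
Suppose that $J$ is a set of at least $\eta N$ such indices. Let $f_j$ be the
normalised projection of $e_j$ to $e_i^\perp$. For distinct $j,l\in J$,
\[
 \ip{f_j}{f_l}=\frac{\gamma_{jl}-\gamma_{ij}\gamma_{il}}
 {\sqrt{(1-\gamma_{ij}^2)(1-\gamma_{il}^2)}}\le3\epsilon .
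\]
By Lemma~\ref{lm:one} and the definition of reach, at least half of $P_i$ satisfies
$r\le\theta/2+CM/n$ and $\ip\omega{f_j}\le z/\sqrt n$ for all $j\in J$. By
\eqref{eq:rho}, the set of such $\omega$ has measure at least $\exp(-O(M))$. A
standard Gaussian vector $\bm G$ in $e_i^\perp$ has length at most $\sqrt n$ with
probability at least $1/2$. Hence
\[
 p:=\prob\left[\max_{j\in J}\ip{\bm G}{f_j}\le z\right]\ge\exp(-O(M)).
\]
On the other hand, let $\bm g_0$ and $\bm g_j$, $j\in J$, be independent standard
Gaussians. Slepian's inequality gives
\begin{align*}
 p&\le\prob\left[\sqrt{3\epsilon}\,\bm g_0
      +\sqrt{1-3\epsilon}\max_{j\in J}\bm g_j\le z\right]\\
  &\le\prob\left[\sqrt{3\epsilon}\,\bm g_0\le-\tfrac\eta4\sqrt{2\log N}\right]
      +\prob\left[\max_{j\in J}\bm g_j\le(1-\tfrac\eta2)\sqrt{2\log N}\right]\\
  &\le\exp\left(-\frac{\eta^2\log N}{48\epsilon}\right)+\exp(-N^{\eta/2}).
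\end{align*}
Since $\log N\ge M/5$ and $M=o(n)$, both terms are eventually smaller than
$\exp(-C'M)$ for every constant $C'$. This contradiction proves the claim.

Now sum $a_{ij}$ over ordered close pairs. The claim and Lemma~\ref{lm:reach}(a)
bound the sum from below, and \eqref{eq:pair} bounds it from above. Dividing by
$N^2$, we get
\[
 (1-\eta-o(1))\frac z{\sqrt n}-\frac1n
 \le\frac{1+o(1)}{\sqrt2}\left(\frac1N+\epsilon\right).
\]
Both $1/n$ and $\epsilon$ are $o(z/\sqrt n)$. Letting $\eta\to0$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:crit}
As $n\to\infty$, we have
$\alpha_{\{1/3\}}(n)=(1+o(1))\sqrt{n/(2\log n)}\;V_n$.
\end{theorem}

\begin{proof}
The lower bound is Proposition~\ref{pr:lower}(c). For the upper bound, decompose a
sequence of avoiding sets by Lemma~\ref{lm:decomp}. Lemma~\ref{lm:count} with
$M=2\log n$ shows that at most $(1+o(1))\sqrt{n/(2\log n)}$ parts have measure at
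least $n^{-2}V$. Each of them has measure at most $(1+o(1))V$, by
Lemma~\ref{lm:one}.

All parts have measure at least $\exp(-M_0)V$ for some integer $M_0=o(n)$. For
$2\log n\le M\le M_0$, fewer than $\exp(M/2)$ parts have measure at least
$\exp(-M)V$. Indeed, otherwise Lemma~\ref{lm:count} would fail with
$N=\lfloor\exp(M/2)\rfloor\ge n$. So the remaining parts have total measure at most
\[
 \sum_{M\ge2\log n}\exp(M/2)\exp(1-M)\,V=O(V/n).\qedhere
\]
\end{proof}

\section{The sphere in $\R^3$}\label{sec:three}

The conjecture in \cite{DP} includes the assertion that two caps are optimal, that
is, $\alpha_{\{t\}}(3)=1-\cos(\theta/2)$, for all $0\le t\le\cos\frac{2\pi}5$. By
\eqref{eq:single}, three caps beat two in high dimensions as soon as $t>1/7$. The
same happens on $S^2$, for larger $t$.

\begin{proposition}\label{pr:three}
For $t=\cos\frac{2\pi}5$ we have $\alpha_{\{t\}}(3)>0.2>1-\cos(\theta/2)$. The
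conjecture fails for this $t$, and for all slightly smaller $t$.
\end{proposition}

\begin{proof}
Here $\theta=72^\circ$. Divide $S^2$ into three lunes of angle $120^\circ$. Each lune
is the intersection of two hemispheres, whose poles $z_+$ and $z_-$ are at distance
$30^\circ$ from its centre $e$. In each lune take the set
\[
 B(e,36^\circ)\cap B(z_+,54^\circ)\cap B(z_-,54^\circ).
\]
Its points are less than $72^\circ$ apart, and more than $36^\circ$ from the boundary
of the lune. So the union of the three sets is $\{t\}$-avoiding.

Consider the spherical triangle with sides $54^\circ$, $36^\circ$ and $30^\circ$. By
the cosine rule, the opposite angles satisfy $A<1.965$, $B<0.736$ and $C<0.608$ in
radians. By the Gauss--Bonnet theorem, $B(e,36^\circ)\cap B(z_\pm,54^\circ)$ has area
\[
 2\pi-2A\cos36^\circ-2B\cos54^\circ-2C>1.022 .
\]
The cap $B(e,36^\circ)$ has area less than $1.2$. So each of the three sets has area
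more than $0.844$, and $3\cdot0.844/(4\pi)>0.2$. On the other hand,
$1-\cos36^\circ<0.191$. The construction depends continuously on $\theta$.
\end{proof}

Our upper bounds are asymptotic, and they do not decide the remaining part of the
conjecture on $S^2$, in particular the case $t<0$. We also leave open the
exponential rate of $\alpha_X(n)$ for supercritical $X$, and the size of the ratio
for critical sets other than $\{1/3\}$.

\end{document}
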